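\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hil}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\W}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\fs}{\mathfrak s}
\newcommand{\te}{\theta}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}{\tfrac{i\pi}{2}}
\newcommand{\sy}[1]{[\![#1]\!]}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{\bf On the Minimal Length in Quantum Field Theories\\ with Factorizing S-Matrices}
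\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{The Localization Problem for Factorizing S-Matrices}

A factorizing S-matrix on two-dimensional Minkowski space determines algebras of observables localized in wedges \cite{Sch,Le06}. The algebra of a double cone is defined as the intersection of two wedge algebras. The central problem of this construction is to find out for which double cones the intersection is large.

Buchholz and Lechner \cite{BL} proposed the modular nuclearity condition of \cite{BDL} as a sufficient criterion. In \cite{Le06,Le08}, this condition was stated to hold at large distances for all regular scattering functions $S$, and at all distances if $S(0)=-1$. The minimal length in the first statement was believed to come only from the estimates. However, the proof of \cite[Prop.~5.2.7\,b)]{Le06} counts $n-1$ large factors where about $n^2/4$ can occur. The later treatment \cite{AL} obtains nuclearity for $S(0)=-1$ above a minimal distance, and leaves open what happens below it. Local observables can be characterized by their form factors \cite{BC}, but this has not decided the question. Trivial intersections have been found for free products \cite{LTU} and for twists of norm less than one \cite{CL}. Those models have no unitary S-matrix.

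A characteristic length also appears in the thermodynamic Bethe ansatz (TBA) \cite{YY,Za}. For many scattering functions, the numerical solution of the TBA equation breaks down below a critical inverse temperature $\beta_H>0$. This was observed by Al.~Zamolodchikov (see \cite{CFLNZ}) and by Mussardo and Simon \cite{MS}. In \cite{CFLNZ} it was identified as a Hagedorn transition, and the question was raised whether such theories retain any local structure. For infinite families of free fields, a relation between a maximal temperature and a positive splitting distance is known from \cite{DDFL}.

In the present work we prove that the minimal length is real, and we determine it. For every regular scattering function, of either sign at the origin, it is
\begin{equation}\label{main}
 s_{\min}=\tfrac12\,\beta_H\,.
\end{equation}
A double cone of smaller width contains no observables except the multiples of the identity. For a double cone of larger width, the associated inclusion of wedge algebras is split, and the vacuum is cyclic for the local algebra.

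In particular, the Sinh-Gordon model satisfies the modular nuclearity condition at all distances, as was claimed in \cite{Le06}. For most other scattering functions the corresponding claim \cite[Thm.~5.3.4]{Le06} is false.

The mechanism behind \eqref{main} is the following. The phase shifts of $n$ particles create a phase space proportional to $n$ for each of them, even in vanishing volume. So there are about $e^{\beta_HE}$ states of energy $E$ which sit at the edge of a wedge. In the vacuum, each of them is correlated with its mirror image across a gap of width $s$, with amplitude $e^{-sE}$. If these amplitudes are square summable, the two sides of the gap are independent. If they are not, the correlations can be used to reconstruct the gap from the outside.

\subsection{Overview of this Work}

Section \ref{sec:models} recalls the models and gives two equivalent definitions of $\beta_H$. In section \ref{sec:split}, we use a solution of the TBA equation to count states and prove the split property for $2s>\beta_H$. In section \ref{sec:triv}, we construct such states explicitly and show that there are no local observables for $2s<\beta_H$. The results are summarized and applied in section \ref{sec:phys}, and section \ref{sec:concl} lists what remains open. Two technical proofs are given in the appendix.

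\section{The Models and their Hagedorn Temperature}\label{sec:models}

Throughout, $C$ and $c$ denote positive constants which may change from line to line.

\subsection{Wedge Algebras}

We consider one species of scalar particles of mass $m>0$. A {\em regular scattering function} is a function $S$ which is analytic and bounded on a strip $-a<{\rm Im}\,\zeta<\pi+a$, $a>0$, and satisfies
\[
 \overline{S(\te)}=S(\te)^{-1}=S(-\te)=S(\te+i\pi),\qquad\te\in\R .
\]
This is the class $\mathcal S_0$ of \cite{Le06}. We put
\[
 \sigma:=S(0)=\pm1,\qquad S=\sigma e^{2i\delta},\quad\delta(0)=0,\qquad K:=\delta'/\pi,\qquad Q(\te):=S(\te+\ip).
\]
Since $1/S(\zeta)=S(-\zeta)$, the function $K$ is even, and it is analytic and bounded with all its derivatives on a strip around $\R$. The function $Q$ is real and even on $\R$, with bounded derivative. If $S$ is not constant, then $|Q|<1$ on $\R$ by the maximum principle, and $K>0$ by Hopf's lemma.

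The Hilbert space $\Hil=\bigoplus_n\Hil_n$ is the $S$-symmetric Fock space over $L^2(\R)$. We write $\Om$ for the vacuum and $\DD$ for the vectors of finite particle number. The creation and annihilation operators obey the usual bounds by the particle number, and
\begin{equation}\label{ZF}
\begin{aligned}
 z^\dagger(\te)z^\dagger(\te')&=S(\te-\te')\,z^\dagger(\te')z^\dagger(\te),\\
 z(\te)z^\dagger(\te')&=S(\te'-\te)\,z^\dagger(\te')z(\te)+\delta_{\rm Dirac}(\te-\te').
\end{aligned}
\end{equation}
For $F\in L^2(\R^n)$ we write
\[
 \sy F:=\int F(\te)\,z^\dagger(\te_1)\cdots z^\dagger(\te_n)\Om\;d^n\te=\sqrt{n!}\,P_nF ,
\]
where $P_n$ is the orthogonal projection onto $\Hil_n$. The same operation for the constant function $\sigma$ is denoted $\sy{\,\cdot\,}_\sigma$. As in \cite[Lemma~5.3.3]{Le06}, multiplication by
\begin{equation}\label{Y}
 Y(\te):=\prod_{i<j}e^{i\delta(\te_i-\te_j)}
\end{equation}
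maps $\Hil_n$ unitarily onto the symmetric ($\sigma=1$) or antisymmetric ($\sigma=-1$) functions, and $Y\sy F=\sy{YF}_\sigma$.

The Hamiltonian $H$ multiplies by $m\sum_i\cosh\te_i$. The translation $U(s)$ by $(0,s)$ multiplies by $\prod_ie^{-ims\sinh\te_i}$. We need the following three facts from \cite{Le06}. None of them depends on the estimate mentioned in the Introduction.

\begin{itemize}
\item[(W1)] Let $\phi(f)=z^\dagger(f^+)+z(f^-)$, where $f^\pm$ are the restrictions of the Fourier transform of $f$ to the two mass shells. For real $f$ supported in the left wedge $W_L$, these operators are essentially selfadjoint on $\DD$ and generate the commutant of a type III$_1$ factor $\M$. The vector $\Om$ is cyclic and separating for $\M$. The modular group acts by boosts, with $(\Delta^{1/4}\Psi)_n(\te)=\Psi_n(\te_1-\ip,\dots,\te_n-\ip)$, and the modular conjugation is $(J\Psi)_n(\te)=\overline{\Psi_n(\te_n,\dots,\te_1)}$. For $f,g$ supported in $W_L$, the operators $\phi(f)$ and $J\phi(g)J$ commute on $\DD$ (Thm.~2.1.4 and Props.~4.2.2, 4.2.6, 4.4.1, 4.4.2).
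\item[(W2)] For $s>0$ and $A\in\M$, one has $\M(s):=U(s)\M U(s)^*\subset\M$ and
\[\Xi(s)A:=\Delta^{1/4}U(s)A\Om=e^{-sH}\Delta^{1/4}A\Om,\qquad \|\Delta^{1/4}A\Om\|\le\|A\|\]
(section 5.1).
\item[(W3)] For $A\in\M$, the function $\Psi=(\Delta^{1/4}A\Om)_n$ is analytic for $|{\rm Im}\,\zeta_i|<\eta_0$, where $\eta_0>0$ does not depend on $n$. At points of this domain with $\eta_1<\dots<\eta_n$,
\[
 |\Psi(\te+i\eta)|\le(C/d(\eta))^{n/2}\|A\|,\qquad d(\eta):=\min\{1,\ |\eta_i-\eta_j|:i\ne j\}
\]
(Cor.~5.2.6 and Prop.~5.2.7\,a)).
\end{itemize}

Every double cone is a Poincar\'e transform of some $\OO_s:=W_R\cap(W_L+(0,s))$, where $W_R=-W_L$. We call $s$ its {\em width}. Its algebra is $\A(\OO_s):=\M\cap\M(s)'$.

\subsection{The Thermodynamic Bethe Ansatz Equation}

Let $L(x):=-\sigma\log(1-\sigma e^{-x})$, where $x>0$ is required if $\sigma=1$. This function is positive, decreasing and convex.

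\begin{definition}
The TBA equation at inverse temperature $\beta$ is
\begin{equation}\label{TBA}
 \eps+K*L(\eps)=\beta m\cosh ,
\end{equation}
for a continuous function $\eps$ (positive if $\sigma=1$) with $L(\eps)\in L^1(\R)$. The inverse Hagedorn temperature $\beta_H$ is the infimum of all $\beta>0$ for which \eqref{TBA} has a solution.
\end{definition}

There is a dual description by rapidity densities $\rho\ge0$. In vanishing volume, the density of available states is $K*\rho$. We put $\rho_h:=K*\rho-\rho$ if $\sigma=-1$, and $\rho_h:=K*\rho$ if $\sigma=1$. The entropy and the energy of $\rho$ are
\begin{gather*}
 \Sigma(\rho):=\int\fs(\rho,\rho_h)\,d\te,\qquad \EE(\rho):=\int m\cosh\te\,\rho(\te)\,d\te,\\
 \fs(x,y):=(x+y)\log(x+y)-x\log x-y\log y .
\end{gather*}
We call $\rho$ {\em admissible} if it is even, bounded, piecewise continuous and compactly supported, if $\int\rho>0$, and if $\rho_h$ has a positive lower bound on ${\rm supp}\,\rho$.

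\begin{proposition}\label{prop:var}
$\beta_H$ is finite, and \eqref{TBA} has a solution for every $\beta>\beta_H$. Moreover,
\[
 \beta_H=\sup\{\Sigma(\rho)/\EE(\rho):\rho\text{ admissible}\},
\]
where the supremum of the empty set is $0$. One has $\beta_H>0$ if and only if $\int K>1$ in the case $\sigma=-1$, and if and only if $K\neq0$ in the case $\sigma=1$.
\end{proposition}

The proof is given in appendix \ref{app:var}. The role of $\int K$ was recognized in the numerical work \cite{CFLNZ,CNS}.

\section{The Split Property above the Critical Width}\label{sec:split}

We construct an orthonormal basis of $\Hil$ which consists of two parts. On the first part we use only the bound $\|\Delta^{1/4}A\Om\|\le\|A\|$, and we count its elements precisely. On the second part, the coefficients of $\Delta^{1/4}A\Om$ are of order $e^{-cn^2}$, so that losses of order $n^{Cn}$ do no harm.

In this section $\ell>0$ is a small parameter. Constants which depend on it carry the index $\ell$.

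\subsection{Analytic Properties of the Wavefunctions}

\begin{lemma}\label{lem:type}
Let $A\in\M$ and $G:=Y\cdot(\Delta^{1/4}A\Om)_n$. For $|\eta_i|\le\ell^2$,
\[
 |G(\te+i\eta)|\le(C_\ell n)^{Cn}\|A\|\exp\Big(\sum_i|\eta_i|\Big[\pi\sum_jK(\te_i-\te_j)+C\ell^2n\Big]\Big).
\]
\end{lemma}
\begin{proof}
Taylor's formula gives $|e^{i\delta(x+iy)}|\le\exp(|y|(\pi K(x)+C|y|))$. Suppose that the $\eta_i$ are distinct and $|\eta_i|\le2\ell^2$. Since $|G|$ is symmetric, we may assume that they increase. Then (W3) and $|\eta_i-\eta_j|\le|\eta_i|+|\eta_j|$ give the claim with the prefactor $(C/d(\eta))^{n/2}$.

To remove $d(\eta)$, put $v_j:=\ell^2j/n^2$. By subharmonicity, $\log|G(\zeta)|$ is at most the mean of $\log|G(\zeta+e^{i\alpha}v)|$ over $\alpha\in[0,2\pi]$. The displacement changes the exponent by at most $Cn$. For each pair $i\neq j$, the set of $\alpha$ with $|\eta_i-\eta_j+(v_i-v_j)\sin\alpha|<\tau$ has measure at most $Cn\sqrt\tau/\ell$. Hence the mean of $-\log d(\eta+v\sin\alpha)$ is at most $C\log(C_\ell n)$.
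\end{proof}

A function of exponential type $\omega$ has about $\ell\omega/\pi$ degrees of freedom on an interval of length $\ell$. The next lemma makes this precise. It uses the sampling formula with a Gaussian multiplier \cite{SS}.

\begin{lemma}\label{lem:basis}
Let $I$ be an interval of length $\ell$, and let $0\le\omega\le Cn$. There is an orthonormal basis $(e_j)_{j\ge0}$ of $L^2(I)$ with the following property. If $f$ is analytic near the rectangle ${\rm dist}({\rm Re}\,\zeta,I)\le\ell^2$, $|{\rm Im}\,\zeta|\le\ell^2$, and satisfies $|f(\zeta)|\le e^{\omega|{\rm Im}\,\zeta|}$ there, then $|\jb{e_j,f}|\le1$ for all $j$, and
\[
 |\jb{e_j,f}|\le C_\ell e^{-c_\ell j}\qquad\text{for}\quad j\ge j^*:=\ell\omega/\pi+C\ell^2n+C_\ell .
\]
\end{lemma}
\begin{proof}
The first bound holds for any orthonormal basis, as $\ell\le 1$. Let $h=\ell^2$, $\lambda\ge\lambda_0:=\omega+hn+2\pi/h$, and $\tau=(\lambda-\omega)/2h$. For $x\in I$ consider
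\[
 \frac{\sin\lambda x}{2\pi i}\oint\frac{f(\zeta)\,e^{-\tau(\zeta-x)^2}}{(\zeta-x)\sin\lambda\zeta}\,d\zeta .
\]
The contour is a rectangle with horizontal sides at ${\rm Im}\,\zeta=\pm h$. Its vertical sides pass through extrema of $\sin\lambda x$, at a distance between $h/2$ and $h$ from $I$. On the contour, $|\sin\lambda\zeta|\ge\frac14e^{\lambda|{\rm Im}\,\zeta|}$. So the integral is bounded by $C_\ell e^{-(\lambda-\omega)h/8}\le C_\ell e^{-c_\ell\lambda}$.

By the residue theorem, the integral differs from $f(x)$ by an element of a space $V_\lambda\subset L^2(I)$ which does not depend on $f$. This space is spanned by one function for each enclosed zero of the sine, so $\dim V_\lambda\le(\ell+2h)\lambda/\pi+1$. Choose $(e_j)$ adapted to the increasing spaces $V_{\lambda_0}+V_{2\lambda_0}+\dots+V_{2^k\lambda_0}$, $k\ge0$. Their union is dense, because it approximates all polynomials. The first space has dimension at most $j^*$. The $k$-th has dimension at most $C_\ell2^k\lambda_0$ and approximates $f$ up to $C_\ell\exp(-c_\ell2^k\lambda_0)$. This gives the claim.
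\end{proof}

\subsection{Counting the States}

Put $\te_a:=a\ell$ and $I_a:=[\te_a,\te_a+\ell)$ for $a\in\Z$. The space $\Hil_n$ is the orthogonal sum of the subspaces in which each cell $I_a$ contains a given number $n_a$ of particles. For given $(n_a)$, let $(e_{a,j})_j$ be the basis of Lemma \ref{lem:basis} for the interval $I_a$ and
\[
 \omega_a:=\pi\sum_bn_bK(\te_a-\te_b)+C\ell n .
\]
Since $K'$ is bounded, we can choose $C$ such that the exponent in Lemma \ref{lem:type} is at most $\sum_i\omega_{a_i}|\eta_i|$ on the corresponding product of rectangles. The thresholds satisfy
\begin{equation}\label{jstar}
 1\le j_a^*\le\ell\sum_bn_bK(\te_a-\te_b)+C\ell^2n+C_\ell .
\end{equation}

The normalized non-zero vectors $Y^{-1}\sy{e_{a_1,j_1}\otimes\dots\otimes e_{a_n,j_n}}_\sigma$, one for each multiset $\alpha$ of pairs $(a_i,j_i)$, form an orthonormal basis $(e_\alpha)$ of $\Hil$. On the support of $e_\alpha$,
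\[
 H\ge E_\alpha:=(1-\ell)\,m\sum_i\cosh\te_{a_i}.
\]
Let $x(\alpha)$ be the sum of those $j_i$ which satisfy $j_i\ge j^*_{a_i}$. We call $\alpha$ {\em essential} if $x(\alpha)\le\ell^3n^2$. Finally, we define normal functionals on $\M$ by $f_\alpha(A):=\jb{e_\alpha,\Delta^{1/4}A\Om}$.

\begin{lemma}\label{lem:count}
Let $\beta_1>\beta_H$. If $\ell$ is small enough, then for every $s>0$
\[
 \sum_{\alpha\ {\rm essential}}e^{-\beta_1E_\alpha}<\infty,\qquad
 \sum_{\alpha\ {\rm not\ essential}}\|f_\alpha\|\,e^{-sE_\alpha}<\infty .
\]
\end{lemma}
\begin{proof}
Applying Lemma \ref{lem:basis} in one variable after the other gives $\|f_\alpha\|\le(C_\ell n)^{Cn}e^{-c_\ell x(\alpha)}$. We use one half of the exponential for the summation over the $j_i$, and note that $j_a^*\le C_\ell n$. The second sum is then bounded by
\[
 \sum_n(C_\ell n)^{Cn}e^{-c_\ell\ell^3n^2/2}\Big(C_\ell n\sum_ae^{-s(1-\ell)m\cosh\te_a}\Big)^n<\infty .
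\]

For the first sum, let $\eps$ solve \eqref{TBA} for some $\beta\in(\beta_H,\beta_1)$, and put $\eps_a=\eps(\te_a)$. The number $\#(n_a)$ of essential $\alpha$ with occupation numbers $(n_a)$ is at most $e^{\ell n}\sum_\alpha e^{-x(\alpha)/\ell^2n}$. This sum factorizes over the cells. Bounding each factor by a grand canonical sum with fugacity $e^{-\eps_a}$, we get
\[
 \log\#(n_a)\le\ell n+\sum_a\Big[n_a\eps_a+(j_a^*+1)L(\eps_a)+\sum_{j\ge1}L\Big(\eps_a+\frac j{\ell^2n}\Big)\Big].
\]
The function $\eps-\beta m\cosh$ is bounded, with bounded derivative. So the sum over $j$ is at most $C\ell^2nL(\eps_a)$, and $\sum_a\ell L(\eps_a)\le C$. Furthermore, uniformly in $b$,
\[
 \sum_a\ell K(\te_a-\te_b)L(\eps_a)=(K*L(\eps))(\te_b)+O(\ell).
\]
Inserting \eqref{jstar} and \eqref{TBA} yields
\[
 \log\#(n_a)\le\sum_an_a(\beta m\cosh\te_a+C\ell)+C_\ell .
\]
For small $\ell$, the first sum is therefore at most $C_\ell\prod_a(1-e^{-c\cosh\te_a})^{-1}<\infty$.
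\end{proof}

\subsection{Proof of the Split Property}

\begin{theorem}\label{thm:split}
If $s>\beta_H/2$, the inclusion $\M(s)\subset\M$ is split. If $s>\beta_H$, the map $\Xi(s)$ is nuclear.
\end{theorem}
\begin{proof}
We have $\Xi(s)=\sum_\alpha f_\alpha(\cdot)\,e^{-sH}e_\alpha$ and $\|f_\alpha\|\le1$. So the second statement follows from Lemma \ref{lem:count} with $\beta_1=s$.

For the first statement take $\beta_1=2s$. For $A\in\M$ and $B\in\M'$, (W2) and $\Delta^{-1/4}B^*\Om=J\Delta^{-1/4}B\Om$ give
\begin{equation}\label{bil}
 \jb{\Om,B\,U(s)AU(s)^*\Om}=\sum_\alpha f_\alpha(A)\,\jb{Je^{-sH}e_\alpha,\Delta^{-1/4}B\Om}.
\end{equation}
The terms which are not essential form a norm convergent series of normal product functionals on the von Neumann tensor product $\M\otimes\M'$. For the essential terms, put
\[
 \Psi:=\sum_{\alpha\ {\rm essential}}e_\alpha\otimes Je^{-sH}e_\alpha,\qquad\|\Psi\|^2\le\sum_{\alpha\ {\rm essential}}e^{-2sE_\alpha}<\infty .
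\]
Their sum is the value at $X=A\otimes B$ of $\jb{\Psi,(\Delta\otimes\Delta^{-1})^{1/4}X(\Om\otimes\Om)}$. This is a normal functional of $X$, since $\Delta\otimes\Delta^{-1}$ is the modular operator of $(\M\otimes\M',\Om\otimes\Om)$.

Hence \eqref{bil} extends to a normal functional on $\M(s)\otimes\M'$, which is positive by Kaplansky's density theorem. We conclude as in \cite{BDL}. Since $\Om$ is cyclic, the GNS representation is a normal homomorphism of $\M(s)\otimes\M'$ onto $\M(s)\vee\M'$. It is injective because its domain is a factor. For type III factors, the existence of this isomorphism is equivalent to the split property \cite{DL}.
\end{proof}

\section{The Absence of Local Observables below the Critical Width}\label{sec:triv}

If an operator $X$ is built from fields outside $\OO_s$, then
\begin{equation}\label{tomita}
 \jb{A^*\Om,X\Om}=\jb{X^*\Om,A\Om},\qquad A\in\A(\OO_s).
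\end{equation}
For each $\xi$ in a total subset of $\Om^\perp$, we will find such operators with $X\Om\to\xi$ and $X^*\Om\to0$. They are sums of products of a long Wick word on the left of $\OO_s$ with its mirror image on the right. Related sums of left and right operators are used for $q$-Gaussian algebras \cite{Sn}.

Here the words must meet two requirements. They must be almost orthonormal and numerous enough to exhaust the entropy $\Sigma(\rho)$. Also, partial contractions between a word and its mirror image must be negligible.

\subsection{Wick Products of the Wedge-Local Fields}

A {\em letter} is a function $\chi$ in the Hardy space $H^2$ of the strip $|{\rm Im}\,\zeta|<\pi/2$. For letters $\chi=(\chi_1,\dots,\chi_n)$, we define on $\DD$
\[
 W(\chi):=\sum_{I\subset\{1,\dots,n\}}\int d^n\te\,\prod_{i\in I}\chi_i(\te_i-\ip)\prod_{j\notin I}\chi_j(\te_j+\ip)\prod_{\substack{j\notin I,\ i\in I\\ j<i}}S(\te_i-\te_j)\;\prod_{i\in I}z^\dagger(\te_i)\prod_{j\notin I}z(\te_j).
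\]
Both operator products are in increasing order. The adjoint of $W(\chi)$ on $\DD$ is $W(\overline{\chi_n},\dots,\overline{\chi_1})$, where $\overline\chi$ is the continuation of the complex conjugate from $\R$. We also put $W'(\chi):=U(s)JW(\chi)JU(s)^*$ and
\begin{equation}\label{FI}
 F_I(\te_I;\te_{I^c}):=\prod_{i\in I}\chi_i(\te_i-\ip)\prod_{j\notin I}\chi_j(\te_j)\prod_{\substack{j\notin I,\ i\in I\\ j<i}}Q(\te_i-\te_j).
\end{equation}

\begin{lemma}\label{lem:wick}
Let $\chi,\chi'$ be two sequences of letters, with kernels $F_I$ and $F'_{I'}$.
\begin{itemize}
\item[a)] $W(\chi)$ and $W'(\chi')$ commute on $\DD$, and $X=W(\chi)W'(\chi')$ satisfies \eqref{tomita}.
\item[b)] $W(\chi)W'(\chi')\Om=\sum\sy{c_{I,I'}}$, where the sum runs over all $I,I'$ with $|I^c|=|I'^c|$, and
\[
 c_{I,I'}(\te_I,\te'_{I'})=\prod_{l\in I'}e^{-ims\sinh\te'_l}\cdot\big\langle\,\sy{F'_{I'}(\te'_{I'};\cdot)},\,e^{-sH}\sy{F_I(\te_I;\cdot)}\,\big\rangle .
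\]
The variables of $c_{I,I'}$ are ordered with $I$ increasing, followed by $I'$ decreasing.
\end{itemize}
\end{lemma}
\begin{proof}
a) For a single letter $\chi=f^+(\cdot+\ip)$ with ${\rm supp}f\subset W_L$, we have $W(\chi)=\phi(f)$. These $f^+$ form a dense, boost invariant subspace of the one-particle domain of $\Delta^{-1/2}$, and hence a core. So by (W1) and continuity, for every letter $\chi$ the operator $W(\chi)$ commutes with $\M$ in the sense of matrix elements on $\DD$. Likewise, $W'(\chi')$ commutes with $\M(s)'$ in this sense. It also commutes with $W(\chi)$, because $W'(\chi')=JW(e^{-ms\cosh}\chi')J$.

These properties pass to products. They pass to longer Wick words by induction, since \eqref{ZF} and $S(\te+i\pi)=S(-\te)$ give
\begin{multline*}
 W(\chi_1)W(\chi_2,\dots,\chi_n)=W(\chi_1,\dots,\chi_n)\\
 +\sum_{l\ge2}\int d\te\,\chi_1(\te+\ip)\chi_l(\te-\ip)\,W(Q_\te\chi_2,\dots,Q_\te\chi_{l-1},\chi_{l+1},\dots,\chi_n).
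\end{multline*}
Here $Q_\te=Q(\cdot-\te)$ is analytic and bounded by $1$ on the strip.

b) The vector $W'(\chi')\Om$ equals $\sy{\psi_{n'}\otimes\dots\otimes\psi_1}$, where $\psi_l(\te)=e^{-ims\sinh\te}\,\overline{\chi'_l(\te-\ip)}$. The annihilators in the term $I$ of $W(\chi)$ remove a set $I'^c$ of these functions. Moving this set to the front produces the factors $S(\te'_i-\te'_l)$ with $i\in I'$, $l\notin I'$, $l<i$. Annihilation then pairs the variables in $I^c$ with those in $I'^c$, and the remaining $S$-factors depend only on differences of these variables.

Now shift all contracted variables simultaneously by $-\ip$. Each factor between a contracted and an uncontracted variable stays in the physical strip and turns into $Q$. The functions $\chi_j(\te+\ip)$ and $\psi_l(\te)$ turn into $\chi_j(\te)$ and $e^{-ms\cosh\te}\overline{\chi'_l(\te)}$. This is the stated formula.
\end{proof}

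\subsection{Almost Orthonormal Words}

From now on $\nu$ is a large parameter, and all constants are independent of $\nu$. We fix $\gamma>0$ and write $\jb x=1+|x|$.

\begin{definition}
A system of modes is a finite indexed family of functions $u$, each with a center $y$, such that each interval of length $1/\nu$ contains the centers of boundedly many modes, and
\[
 |u(\te)|\le C_q\sqrt\nu\,\jb{\nu(\te-y)}^{-q}e^{-\gamma\nu(\te-y)^2/2}\qquad\text{for all }q .
\]
It is almost orthonormal if $|\jb{u,u'}-\delta_{uu'}|\le C_q\nu^{-1}\jb{\nu(y-y')}^{-q}$ for all $q$ whenever $|y-y'|\le\nu^{-1/2}$.

A word $w$ is a sequence of $n\le3\nu$ modes $u_i$ with centers $y_i$, without repetitions if $\sigma=-1$. We write $u_w=u_1\otimes\dots\otimes u_n$, and $m_w$ for the product of the factorials of the multiplicities.

An amplitude of order $r$ for $w$ is a function $A=e^{i\Theta}\prod_iA_i(\te_i)$, where $\Theta$ is real and a sum of functions of at most two variables, and
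\begin{align*}
 |\partial_i\Theta|&\le C\Big(\nu|\te_i-y_i|+\sum_j|\te_j-y_j|\Big),& |\partial_i\partial_j\Theta|&\le C\quad(i\ne j),\\
 |A_i|&\le1,& |A_i'|&\le C(r+\nu|\te_i-y_i|).
\end{align*}
\end{definition}

\begin{lemma}\label{lem:gram}
a) Consider words of equal length, no two of which are rearrangements of each other, with amplitudes $A_w$ of order $r$. If the system is almost orthonormal, then
\[
 \Big\|\sum_wa_wm_w^{-1/2}\sy{A_wu_w}_\sigma\Big\|^2\le Ce^{Cr}\sum_w|a_w|^2 .
\]
For a general system the same holds with an additional factor $C^\nu$.

b) Suppose that the system is almost orthonormal, that the multiplicities in $w$ are bounded, and that $A_i=e^{-\gamma\nu(\te_i-y_i)^2/2}$. Then $m_w^{-1}\|\sy{Au_w}_\sigma\|^2\ge c$ for large $\nu$.
\end{lemma}

The proof is given in appendix \ref{app:gram}. The lemma applies to $\Hil$ because $\delta''$ is bounded. Indeed, expanding \eqref{Y} to first order around the centers gives
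\begin{equation}\label{lin}
 Y(\te)={\rm const}\cdot e^{i\Theta(\te)}\prod_ie^{i\Phi_i\te_i},\qquad\Phi_i:=\pi\sum_{j>i}K(y_i-y_j)-\pi\sum_{j<i}K(y_i-y_j),
\end{equation}
with $\Theta$ as in the definition.

We will often treat a set $Z$ of variables as parameters, and call them {\em frozen}. Moving them to the front and using $P_n=P_n(1\otimes P_{n-|Z|})$ gives
\begin{equation}\label{freeze}
 \|\sy F\|^2\le n^{|Z|}\int d\te_Z\,\|\sy{\tilde F(\te_Z;\cdot)}\|^2 .
\end{equation}
Here $\tilde F$ is $F$ times the $S$-factors from the reordering. In each remaining variable, these factors form a phase with derivative $O(|Z|)$. Omitting the frozen variables from \eqref{lin} also changes each $\Phi_i$ by $O(|Z|)$. Both effects can be absorbed in an amplitude of order $|Z|$.

\subsection{Construction of the Words}

Let $0<2s<\beta_H$. By Proposition \ref{prop:var}, $S$ is not constant, and there is an admissible $\rho$ with
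\[
 \int\rho=1,\qquad{\rm supp}\,\rho\subset[-R,R],\qquad\Sigma(\rho)>2s\,\EE(\rho).
\]
Put $\rho_s:=K*\rho$ and $\tilde\rho:=(\rho_s-\mu/\pi)/(1+\mu)$. We choose the margin $\mu\in(0,1)$ so small that the following conditions hold.
\begin{itemize}
\item[i)] On $[-R,R]$ we have $\tilde\rho>0$, and also $\tilde\rho\ge\rho$ if $\sigma=-1$.
\item[ii)] $|Q(\te)|\le e^{-4\mu}$ for $|\te|\le2R+60$.
\item[iii)] The entropy of $\rho$, computed with $\tilde\rho$ in place of $K*\rho$, exceeds $2s\,\EE(\rho)+4\mu$.
\end{itemize}
We set $\gamma:=\mu/100$. Next we fix a large integer $p$, and finally we let $\nu\to\infty$. The constants in terms $O(\nu/p)$ do not depend on $p$. All other constants may.

Choose a Schwartz function $h$ whose Fourier transform is supported in $|x|<(1+\mu)/2p$ and whose translates by $2\pi p\Z$ are orthonormal. This only requires that the $1/p$-periodization of $|\hat h|^2$ is a suitable constant. Put $h_\nu(\te):=\sqrt\nu\,h(\nu\te)$.

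A {\em block} is a pair $(y,x)$ with
\[
 y\in\frac{2\pi p^2}\nu\Z\cap[-R,R],\qquad x\in\frac{(1+\mu)\nu}p\Z,\qquad|x|\le\pi\nu\rho_s(y)-\mu\nu .
\]
It has the $p$ {\em positions} $y+2\pi pj/\nu$, $0\le j<p$, and it has $\lfloor p\rho(y)/\tilde\rho(y)\rfloor$ {\em slots}. We order the blocks by increasing
\[
 \tau:=-\frac x{\pi\nu\rho_s(y)-\mu\nu}\in[-1,1],
\]
breaking ties arbitrarily. The slots are numbered $i=1,\dots,N$ accordingly, and $y_i,x_i,\tau_i$ denote the data of the block of slot $i$.

For each $y$, the number of slots with $\tau_i<\tau$, or with $\tau_i\le\tau$, is $\pi p^2(1+\tau)\rho(y)+O(p)$. Riemann sums then give, uniformly in $\te$ and $i$,
\begin{equation}\label{sums}
\begin{gathered}
 N=\nu+O(\nu/p),\qquad i=\tfrac12N(1+\tau_i)+O(\nu/p),\\
 \sum_jK(\te-y_j)=\nu\rho_s(\te)+O(\nu/p),\qquad\Phi_i=-\pi\nu\tau_i\rho_s(y_i)+O(\nu/p).
\end{gathered}
\end{equation}

Let $\W$ be the set of all ways $w$ to assign to each slot a position $y_i^w$ of its block. Within each block, the positions must increase strictly if $\sigma=-1$, and weakly if $\sigma=1$. Put $E:=\sum_im\cosh y_i$. By Stirling's formula and iii), for large $p$ and $\nu$,
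\begin{equation}\label{entropy}
 \tfrac12\log|\W|\ge sE+\mu\nu .
\end{equation}

We define the letters
\begin{equation}\label{letters}
 \chi_i^w(\te):=e^{i\kappa_i\te}\,e^{-\gamma\nu(\te-y_i)^2}\,h_\nu(\te-y_i^w),\qquad\kappa_i:=x_i-\Phi_i-\kappa_0 ,
\end{equation}
where $\kappa_0=O(\nu/p)$ will be chosen below. By \eqref{sums},
\begin{equation}\label{kappa}
 \kappa_i=\frac{\mu\nu}N(2i-N-1)+O(\nu/p).
\end{equation}
This slope of the frequencies will suppress the partial contractions.

To each block $(y,x)$ and each of its positions $\tilde y$ we associate the mode
\begin{equation}\label{modes}
 u(\te)=e^{i(x-\kappa_0)\te}\,e^{-\gamma\nu(\te-y)^2/2}\,h_\nu(\te-\tilde y)
\end{equation}
with center $y$. Without their Gaussian factors these functions are orthonormal. The Gaussians differ from $1$ by $O(\nu(\te-y)^2)$, so the modes form an almost orthonormal system. Each $w\in\W$ defines a word of these modes. By \eqref{lin} and Lemma \ref{lem:gram},
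\begin{equation}\label{norms}
 c\le m_w^{-1}\|\sy{\chi^w}\|^2\le C,\qquad\chi^w:=\chi_1^w\otimes\dots\otimes\chi_N^w .
\end{equation}

We write $\chi^w_t$ for the letters $\chi_i^w(\cdot-t)$, and $\vartheta_i:=\te_i-y_i-t$. We need a remark on the energy of such words, possibly with a set $Z$ of slots omitted. Outside the set $\sum_i\vartheta_i^2\le\frac12\log^2\nu$, the Gaussians in \eqref{modes} contribute at most $\exp(-\frac14\gamma\nu\log^2\nu)$. Even after multiplication by $\sqrt{N!}$, this is smaller than any exponential of $\nu$. Inside this set, $\sum_i|\vartheta_i|e^{|\vartheta_i|}=o(\nu)$. Since $\rho$ is even, $\sum_i\sinh y_i=0$. So up to a part which is smaller than any exponential, the word is supported where
\begin{equation}\label{energy}
 |H-E\cosh t|\le(C|Z|+o(\nu))\cosh t .
\end{equation}

Finally, we average over boosts in order to control the modular operator. Put
\[
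 g(t):=\sqrt{\gamma\nu/\pi}\,e^{-\gamma\nu t^2},\qquad v_w:=m_w^{-1/2}\int g(t)\sy{\chi^w_t}\,dt,\qquad\NN:=\sum_{w\in\W}\jb{v_w,e^{-sH}v_w}.
\]

\begin{lemma}\label{lem:N}
One can choose $\kappa_0=O(\nu/p)$ such that $\NN\ge|\W|\,e^{-sE-o(\nu)}$.
\end{lemma}
\begin{proof}
Let $D=-i\sum_j\partial_j$, so that $v_w=m_w^{-1/2}e^{-D^2/4\gamma\nu}\sy{\chi^w}$. First take $\kappa_0=0$. By \eqref{kappa}, $\sum_i\kappa_i=O(\nu^2/p)$, and hence
\[
 \|e^{\pm D/p}\sy{\chi^w}\|\le\sqrt{N!}\,\prod_j\|\chi_j^w(\cdot\mp i/p)\|\le\sqrt{N!}\;e^{O(\nu^2/p^2)}.
\]
So up to a negligible part, the spectral measure of $D$ in $\sy{\chi^w}$ is supported in an interval $|D|\le O(\nu^2/p)$. By \eqref{norms}, some subinterval of length one carries weight at least $c|\W|\nu^{-2}$, summed over the vectors $m_w^{-1/2}\sy{\chi^w}$.

Changing $\kappa_0$ translates all these measures by $-N\kappa_0$. We choose $\kappa_0$ so that the subinterval moves to the origin. Then $\sum_w\|v_w\|^2\ge c|\W|\nu^{-2}$. The region $|t|>\nu^{-1/4}$ contributes at most $Ce^{-c\sqrt\nu}$ to $v_w$. On the rest, \eqref{energy} gives $H\le E+o(\nu)$, and the claim follows.
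\end{proof}

Let $F_I^{w,t}$ be the kernel \eqref{FI} of $\chi^w_t$. It is an entire function of $t$.

\begin{lemma}\label{lem:weight}
Fix $k\in\mathbb N$. Let $Z$ be one of the sets $I$ and $I^c$, and assume $|Z|\le N/2+k$. For real $t$, put $\hat t=t$ if $Z=I$, and $\hat t=t-\ip$ if $Z=I^c$. Then for large $p$ and $\nu$,
\[
 F_I^{w,\hat t}=e^{-\mu\nu|Z|/2}\prod_{i\in Z}f_i(\te_i)\prod_{j\notin Z}B_j(\te_j)\,e^{\gamma\nu\vartheta_j^2/2}\chi_j^w(\te_j-t).
\]
Here $\|f_i\|_2\le1$, and $f_i$ depends on $w$ only through $y_i^w$. The functions $B_j$ depend on $\te_Z$ but not on $w$, and they satisfy $|B_j|\le1$ and $|B_j'|\le C(|Z|+\nu|\vartheta_j|)$.
\end{lemma}
\begin{proof}
By the choice of $\hat t$, only the letters in $Z$ are evaluated off the real line. Let $\iota$ be the number of factors $Q$ in \eqref{FI}. Then
\[
 \sum_{i\in I}(2i-N-1)=-\sum_{i\notin I}(2i-N-1)=2\iota-|I||I^c| .
\]
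We also have $\|h_\nu(\cdot\pm\ip)\|_2\le e^{\pi\nu/2p}$. So by \eqref{kappa}, in both cases the letters in $Z$ contribute the Gaussians $e^{-\gamma\nu\vartheta_i^2}$, functions of norm at most one, and the constant
\begin{equation}\label{const}
 \exp\Big(\frac{\pi\mu\nu}{2N}\big(2\iota-|I||I^c|\big)+|Z|\Big(\frac{\pi^2\gamma\nu}4+O(\nu/p)\Big)\Big).
\end{equation}

For all real $\te_i,\te_j$,
\begin{equation}\label{Qb}
 |Q(\te_i-\te_j)|\le\exp\big(-4\mu+\tfrac\gamma4(\vartheta_i^2+\vartheta_j^2)\big).
\end{equation}
Indeed, the right side is at least one if $\vartheta_i^2+\vartheta_j^2\ge1600$, and otherwise ii) applies. Each factor $Q$ joins a slot $i\in Z$ to a slot $j\notin Z$. For $j\notin Z$ put
\[
 B_j:=e^{-\gamma\nu\vartheta_j^2/2}\prod_{i\in Z\text{ joined to }j}e^{4\mu-\gamma\vartheta_i^2/4}\,Q(\te_i-\te_j).
\]
The bounds on $B_j$ follow from \eqref{Qb} and $|Z|\le\nu$. The compensating factors $e^{\gamma\vartheta_i^2/4}$ are absorbed by the Gaussians of the letters in $Z$.

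It remains to multiply \eqref{const} by $e^{-4\mu\iota}$. We have $\pi\nu/N\le4$, $|I||I^c|\ge|Z|(N/2-k)$, and $\frac\pi4-\frac{\pi^2}{400}>\frac34$. So the product is at most $e^{-\mu\nu|Z|/2}$.
\end{proof}

\subsection{Proof of the Triviality of the Local Algebras}

Let $k\ge1$, and let $b=(b_1,\dots,b_k)$ be letters which do not depend on $\nu$. Put $\xi:=\sy{b_1(\cdot-\ip)\otimes\dots\otimes b_k(\cdot-\ip)}$ and
\[
 X_\nu:=\frac1\NN\sum_{w\in\W}\frac1{m_w}\iint dt\,dt'\,g(t)g(t')\;W(b,\chi^w_t)\,W'(\chi^w_{t'}).
\]

\begin{proposition}\label{prop:X}
$X_\nu\Om\to\xi$ and $X_\nu^*\Om\to0$ in norm as $\nu\to\infty$.
\end{proposition}
\begin{proof}
The operator $X_\nu^*$ has the same form as $X_\nu$, with all letters conjugated and their order reversed. This operation preserves \eqref{kappa} and all other properties of the words, and it replaces $v_w$ by $Jv_w$. The only difference is that the letters $b$ now stand last instead of first.

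We expand both vectors by Lemma \ref{lem:wick}\,b). In a given term, let $u$ and $u'$ be the numbers of uncontracted letters of $\chi^w_t$ and of $\chi^w_{t'}$. Then $u'\le u\le u'+k$. The variables of the letters $b$ will always be frozen. The factors $Q$ which involve them are bounded by one and can be absorbed in the amplitudes. So the first two steps below apply to both vectors.

\medskip
{\em Step 1: Terms with $u\ge1$ and $u'\le N/2$.} We estimate each $w,t,t'$ separately. By the Schwarz inequality,
\[
 |c_{I,I'}|\le\|e^{-sH/2}\sy{F_I(\te_I;\cdot)}\|\cdot\|e^{-sH/2}\sy{F'_{I'}(\te'_{I'};\cdot)}\| .
\]
In the first factor, apply Lemma \ref{lem:weight} with $Z$ the set of uncontracted slots, and freeze the contracted letters $b$ by \eqref{freeze}. By \eqref{lin}, multiplication by $Y$ turns what remains into a word of translated modes \eqref{modes}, with an amplitude of order $u+k$. Now Lemma \ref{lem:gram}\,a) and \eqref{energy} bound the $L^2(d\te_I)$-norm of the first factor by
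\[
 m_w^{1/2}\exp\big(-\tfrac12\mu\nu u-\tfrac12sE+Cu+o(\nu)\big).
\]
The second factor obeys the same bound with $u'$.

We have $\|\sy{c_{I,I'}}\|\le\sqrt{(2u+k)!}\,\|c_{I,I'}\|_2$, and there are at most $\nu^{Cu}$ terms with given $u$. By Lemma \ref{lem:N}, these terms contribute at most
\[
 \frac{|\W|}\NN\,e^{-sE+o(\nu)}\sum_{u\ge1}\nu^{Cu}e^{-\mu\nu u/2}\le e^{-\mu\nu/2+o(\nu)}\longrightarrow0 .
\]

\medskip
{\em Step 2: Terms with $j:=N-u'<N/2$ contractions.} Here we use the orthogonality of different $w$. Shift the integrations over $t$ and $t'$ by $-\ip$, the latter inside the antilinear argument of the scalar product. This multiplies $|g(t)g(t')|$ by $e^{\pi^2\gamma\nu/2}$. Apply Lemma \ref{lem:weight} to both words, with $Z$ the set of contracted slots. This yields a factor of at most $e^{-\mu\nu j/2}$.

The scalar product in $c_{I,I'}$ is a sum of $j!$ integrals over the contracted variables, with weights of modulus at most one. We fix one of these integrals, and the positions of all contracted slots, for which there are at most $p^{2j}$ choices. We also fix $t$, $t'$ and all frozen variables. What remains is a sum over $w$ of vectors made of the uncontracted letters of both words.

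In the phase $Y$ of the combined word, the factors within each half are expanded as in \eqref{lin}. The factors between the halves are expanded as
\[
 \delta(\te_i-\te_l')=\delta(\te_i-y_l-t')-\delta(\te_l'-y_i-t)+{\rm const}+r_{il}.
\]
The remainder $r_{il}$ can be included in $\Theta$. Put $\Psi_t(\te):=\sum_{l=1}^N\delta(\te-y_l-t)$. Up to an amplitude of order $2j+k$, the combined word then consists of the left and right modes
\begin{equation}\label{LR}
 e^{i\Psi_{t'}(\te)}\,u_1(\te-t),\qquad e^{-i\Psi_t(\te)-ims\sinh\te}\;\overline{u_2(\te-t')},
\end{equation}
where $u_1,u_2$ run through \eqref{modes}. Together they form a system.

We claim that for any fixed $T$, this system is almost orthonormal if $|t|,|t'|\le T$. For two left modes or two right modes this is clear. So let $u_1,u_2$ belong to blocks $(y,x)$ and $(y',x')$ with $|y+t-y'-t'|\le\nu^{-1/2}$. The scalar product of the two functions \eqref{LR} is the integral of two translates of $h_\nu$, two Gaussians and a phase. By \eqref{sums}, the derivative of this phase at $y+t$ is
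\[
 x+x'+\pi\nu\rho_s(y)+\pi\nu\rho_s(y')+O(\nu/p)\ \ge\ \mu\nu .
\]
The product of the translates of $h_\nu$ contains only frequencies below $2\nu/p<\mu\nu$. So the integral vanishes if we linearize the phase and omit the Gaussians. The error made in doing so is $O(\nu^{-1}\jb{\nu(y+t-y'-t')}^{-q})$ for every $q$. This proves the claim.

Since the contracted positions are fixed, different $w$ give combined words which are not rearrangements of each other. Their multiplicity factors are at most $m_w^2$. Hence by Lemma \ref{lem:gram}\,a), the sum over $w$ with coefficients $m_w^{-1}$ has norm at most $Ce^{Cj}|\W|^{1/2}$. If $|t|>T$ or $|t'|>T$, there is an additional factor $C^\nu$. It is compensated by the decay of $g$ if $T$ is large.

We now integrate over the frozen variables, using Minkowski's inequality and $\|f_i\|_2\le1$ for the contracted ones, and \eqref{freeze} for the others. By Lemma \ref{lem:N} and \eqref{entropy}, all terms of this step contribute at most
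\[
 \frac{|\W|^{1/2}}\NN\,e^{\pi^2\gamma\nu/2}\sum_{j\ge0}\nu^{C(j+1)}e^{-\mu\nu j/2}\le\exp\Big(-\mu\nu+\frac{\pi^2\mu\nu}{200}+o(\nu)\Big)\longrightarrow0 .
\]

\medskip
{\em Step 3: The term with $u=0$.} In this term exactly the letters $b$ are uncontracted. In $X_\nu\Om$ they stand first, so \eqref{FI} contains no factor $Q$. By the definition of $\NN$, the term equals $\xi$.

In $X_\nu^*\Om$ they stand last, and the term is $\sy{\Gamma_\nu\cdot\overline{b_k}(\cdot-\ip)\otimes\dots\otimes\overline{b_1}(\cdot-\ip)}$, where
\[
 \Gamma_\nu(\lambda_1,\dots,\lambda_k)=\int dP_\nu(\te)\prod_{i=1}^k\prod_{j=1}^NQ(\lambda_i-\te_j),\qquad dP_\nu:=\frac1\NN\sum_w|v_w(\te)|^2e^{-sH}d^N\te .
\]
$P_\nu$ is a probability measure, so $|\Gamma_\nu|\le1$. By \eqref{norms} and Lemma \ref{lem:N}, $P_\nu(H>2E)\to0$. If $H\le2E$, at least half of the $\te_j$ lie in a fixed compact interval. Since $|Q|<1$, it follows that $\Gamma_\nu\to0$ pointwise. So the term tends to zero by dominated convergence.
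\end{proof}

\begin{theorem}\label{thm:triv}
If $s<\beta_H/2$, then $\A(\OO_s)=\mathbb C\cdot1$.
\end{theorem}
\begin{proof}
Let $A\in\A(\OO_s)$. By Lemma \ref{lem:wick}\,a), equation \eqref{tomita} holds for $X_\nu$. Proposition \ref{prop:X} then gives $\jb{A^*\Om,\xi}=0$. The vectors $\xi$ are total in $\Om^\perp$, so $A^*\Om\in\mathbb C\,\Om$. As $\Om$ separates $\M$, the operator $A$ is a multiple of the identity.
\end{proof}

\section{Physical Properties of the Models}\label{sec:phys}

We summarize the results of the last two sections.

\begin{theorem}\label{thm:main}
Let $S$ be a regular scattering function, and let
\[
 s_{\min}:=\frac{\beta_H}2=\sup_{\rho\ {\rm admissible}}\frac{\Sigma(\rho)}{2\,\EE(\rho)}<\infty .
\]
\begin{itemize}
\item[a)] The algebra of every double cone of width $s<s_{\min}$ is trivial. In particular, the split property and the modular nuclearity condition fail at these distances.
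\item[b)] For every double cone of width $s>s_{\min}$, the associated wedge inclusion is split. The local algebra is a type III$_1$ factor which has $\Om$ as a cyclic vector.
\item[c)] The local net is asymptotically complete, and its S-matrix is the factorizing S-matrix given by $S$.
\end{itemize}
\end{theorem}
\begin{proof}
The split property at distance $s$ implies $\A(\OO_s)\cong\M\otimes\M'$, which is a type III$_1$ factor (see the proof of \cite[Prop.~2.2.3]{Le06}). Nuclearity implies the split property \cite{BDL}. So a), and b) except for the cyclicity, follow from Theorems \ref{thm:triv} and \ref{thm:split}.

The proof of cyclicity in \cite[Lemmas 2.2.4, 2.2.5, Prop.~2.2.6]{Le06} involves an auxiliary double cone whose closure lies in $\OO_s$. It uses the split property only at distances not less than the width of this double cone, which we can choose above $s_{\min}$. Statement c) then follows from \cite[Thm.~6.1.2]{Le06}, whose proof requires cyclicity for one double cone only.
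\end{proof}

To evaluate $s_{\min}$, recall that $S$ is, up to a sign, a Blaschke product in the variable $\sinh\te$ \cite[App.~B.1]{Le06}. Each factor increases the phase of $S$ by $2\pi$ along $\R$. So the number of factors is $d:=\int K\in\{0,1,\dots,\infty\}$.

\begin{corollary}
There are non-trivial observables in arbitrarily small double cones if and only if $S=\pm1$ or
\[
 S(\te)=\frac{\sinh\te-ib}{\sinh\te+ib},\qquad b>0 .
\]
In these models, which include the Sinh-Gordon model ($b\le1$), the map $\Xi(s)$ is nuclear for all $s>0$.
\end{corollary}
\begin{proof}
By Proposition \ref{prop:var}, $\beta_H=0$ if and only if $d=0$, or $d=1$ and $\sigma=-1$. Since $S(-\te)=\overline{S(\te)}$, a single Blaschke factor has a purely imaginary zero. Now apply Theorems \ref{thm:main} and \ref{thm:split}.
\end{proof}

\begin{corollary}
Let $d<\infty$. Put $d'=d-1$ if $\sigma=-1$ and $d'=d$ if $\sigma=1$, and assume $d'\ge1$. Then
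\[
 0<s_{\min}\le\frac{(d'+1)\log(d'+1)-d'\log d'}{2m}.
\]
For $S(\te)=\sigma\big(\frac{ib-\sinh\te}{ib+\sinh\te}\big)^d$, the minimal length converges to this bound as $b\to0$.
\end{corollary}
\begin{proof}
The function $\fs$ is concave and homogeneous, and $\int\rho_h=d'\int\rho$. So $\Sigma(\rho)\le\fs(1,d')\int\rho$, while $\EE(\rho)\ge m\int\rho$. This gives the upper bound.

In the example, $K=d\,K_b$, where $K_b$ is an even approximate identity. Take $\rho(\te)=(a-|\te|)_+$. For small $b$ we have $K_b*\rho\ge\frac23\rho$, by uniform convergence for $|\te|\le a/2$ and by local convexity for $|\te|\ge a/2$. Hence $\rho$ is admissible, and $\Sigma(\rho)\to\fs(1,d')\int\rho$ as $b\to0$. Finally let $a\to0$.
\end{proof}

For example, for $d=2$ and $\sigma=-1$ the minimal length tends to $(\log2)/m$ as $b\to0$. In the same limit, $S$ tends to the Ising scattering function $-1$, whose minimal length is zero. So the minimal length does not become small when the interaction is switched off in this way.

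\section{Conclusion and Outlook}\label{sec:concl}

For every regular scalar scattering function, we have determined which double cones contain observables, with the exception of a single width. Away from that width, the split property used in \cite{BL} is necessary as well as sufficient for the existence of local observables. The result also gives the critical radius of the TBA equation a meaning in the vacuum sector: it is twice the smallest length at which the theory has observables.

Several questions remain open. We do not know what happens at $s=s_{\min}$, nor whether $\Xi(s)$ is nuclear for $s_{\min}<s\le2s_{\min}$. Our proofs use the scalar phase \eqref{Y}, so they do not cover non-diagonal S-matrices, although a relation like \eqref{main} is to be expected there too. Bound states and unbounded kernels $K$ are not covered either. Finally, the most ambitious problem raised in \cite{Le06}, the construction of interacting local theories in four dimensions, is not addressed here.

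\appendix
\section{Technical Proofs}

\subsection{The Variational Formula for $\beta_H$}\label{app:var}

\begin{proof}[Proof of Proposition \ref{prop:var}]
Call $\eps$ a supersolution if it satisfies \eqref{TBA} with $\le$ in place of equality. Given a supersolution $\eps$, put $\eps_0=\beta m\cosh$ and $\eps_{j+1}=\beta m\cosh-K*L(\eps_j)$. This sequence decreases and stays above $\eps$, so it converges to a solution. A solution is a supersolution for all larger $\beta$, and $m\cosh$ is a supersolution for large $\beta$. This proves the first sentence.

We have the Legendre formula
\begin{equation}\label{leg}
 \fs(\rho,\rho_h)=\inf_x\big(\rho\,x+(K*\rho)\,L(x)\big),
\end{equation}
where the infimum is $-\infty$ if $\rho_h<0$. If $\eps$ is a solution and $\rho$ is admissible, this gives $\Sigma(\rho)\le\int\rho\,(\eps+K*L(\eps))=\beta\EE(\rho)$. So the supremum is at most $\beta_H$.

Conversely, let $0<\beta<\beta'<\beta_H$. Let $\mathcal Y$ be the convex set of continuous functions $\eps=o(\cosh)$ with $L(\eps)\in L^1$, positive if $\sigma=1$. Let $\mathcal X$ be the vaguely compact set of positive measures with $\EE\le1$. The function $f(\rho,\eps)=\int(\eps+K*L(\eps))\,d\rho$ is continuous and affine in $\rho\in\mathcal X$, and convex in $\eps\in\mathcal Y$. No $\eps\in\mathcal Y$ is a supersolution at $\beta'$, so $\max_\rho f(\rho,\eps)\ge\beta'$ for all $\eps$. By the minimax theorem \cite{Fan}, there is $\rho\in\mathcal X$ with $F(\rho):=\inf_\eps f(\rho,\eps)\ge\beta'$.

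The function $F$ is concave and invariant under translations and reflection. After symmetrizing $\rho$ and convolving it with a narrow Gaussian, we may thus assume that $\rho$ is smooth, positive and even, with $F(\rho)>\beta\EE(\rho)$. Choose $\eps$ almost minimizing in \eqref{leg} on $[-R,R]$, and equal to $1+\te^2$ outside a slightly larger interval. Letting $R\to\infty$ shows that $\rho_h\ge0$ and $\int\fs(\rho,\rho_h)>\beta\EE(\rho)$.

It remains to truncate $\rho$. If $\sigma=1$, we take $\rho_R=\rho1_{[-R,R]}$ and use monotone convergence.

If $\sigma=-1$, then $\rho_h$ does not vanish identically, and so $\int K>1$. Convolution with $K$ on a long symmetric interval then has an eigenvalue $1+a>1$, with an even and strictly positive eigenfunction $e_0$. Extend $e_0$ by zero and put $e=e_0*1_{[-R,R]}$. Then $K*e-e\ge ae$ and $\EE(e)\le Ce^R$, and $e\ge c$ on $[-R,R]$. Put
\[
 \rho_R:=\rho1_{[-R,R]}+C_1d_R\,e,\qquad d_R:=\|K\|_\infty\int_{|\te|>R}\rho=o(e^{-R}).
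\]
For large $C_1$, the hole density of $\rho_R$ is at least $\rho_h+d_R$ on $[-R,R]$, and at least $K*(\rho1_{[-R,R]})$ elsewhere. So $\rho_R$ is admissible. Since $\fs$ increases in both variables, $\Sigma(\rho_R)\ge\int_{-R}^R\fs(\rho,\rho_h)$.

In both cases $\EE(\rho_R)\to\EE(\rho)$, and so $\Sigma(\rho_R)>\beta\EE(\rho_R)$ for large $R$. This proves the formula for $\beta_H$.

Admissible densities have positive entropy. For $\sigma=1$, they exist if and only if $K\ne0$. For $\sigma=-1$, integrating $\rho_h$ shows that their existence requires $\int K>1$, and in that case $e_0$ is admissible.
\end{proof}

\subsection{The Gram Matrix of the Words}\label{app:gram}

\begin{proof}[Proof of Lemma \ref{lem:gram}]
a) The Gram matrix of the vectors $m_w^{-1/2}\sy{A_wu_w}_\sigma$ is
\[
 G_{ww'}=(m_wm_{w'})^{-1/2}\sum_{\pi}\pm\int B_\pi(\te)\prod_i\overline{u_i'(\te_i)}\,u_i(\te_i)\,d^n\te .
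\]
Here $(u_i')$ is the rearrangement of $w'$ by the permutation $\pi$, and $B_\pi$ is the product of $A_w$ with the permuted complex conjugate of $A_{w'}$.

For modes $u,u'$ with centers $y,y'$, write
\[
 \overline{u'}u=\jb{u',u}\,\nu1_{[y,y+1/\nu]}+\partial_\te H_{uu'},
\]
where $H_{uu'}$ vanishes at infinity. The decay of the modes gives, for all $q$,
\[
 |H_{uu'}(\te)|\le C_q\jb{\nu(y-y')}^{-q}\jb{\nu(\te-y)}^{-q}e^{-c\nu(y-y')^2-c\nu(\te-y)^2}.
\]
Insert this decomposition in each variable. Let $V$ be the set of variables in which the second term is chosen, and put $d=|V|$. We integrate by parts once in each of these variables.

The phase of $B_\pi$ is a sum of functions of at most two variables. So $\partial^VB_\pi$ is a sum over the partial matchings of $V$. A matched pair contributes at most $C$. An unmatched variable $i$ contributes at most $C(r+X+\nu|\te_i-y_i|+\nu|\te_i-y_i'|)$, where $X=\sum_j(|\te_j-y_j|+|\te_j-y_j'|)$. For $z\ge0$, the sum of $z^{\#{\rm unmatched}}$ over all matchings is at most $(z+\sqrt d)^d$. Together with $(1+X/\sqrt d)^d\le e^{\sqrt dX}$, this gives
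\[
 |\partial^VB_\pi|\le\big(C(r+\sqrt d)\big)^de^{\sqrt dX}\prod_{i\in V}\jb{\nu(\te_i-y_i)}\jb{\nu(\te_i-y_i')}.
\]

This bound factorizes over the variables. Since $\sqrt d\le2\sqrt\nu$, the Gaussians absorb the exponential. Put $\omega_i:=\jb{\nu(y_i-y_i')}^{-2}$. In an almost orthonormal system, the variable $i$ then contributes at most
\begin{equation}\label{contrib}
 C\omega_i/\nu\quad\text{if }i\in V\text{ or }u_i'\ne u_i,\qquad e^{2\sqrt d/\nu}(1+C/\nu)\quad\text{otherwise.}
\end{equation}
The sum of $\omega_i$ over all modes $u_i'$ is bounded. Summing over $V$ and over all sequences $(u_i')$ of modes therefore gives at most
\[
 C\sum_d\binom nd\Big(\frac{C(r+\sqrt d)}\nu\Big)^d\le C\sum_d\frac{(C(r+\sqrt d))^d}{d!}\le Ce^{Cr}.
\]
In a general system, a variable $i\notin V$ contributes at most $C\omega_i$, which costs the factor $C^\nu$.

Each sequence $(u_i')$ comes from at most one word $w'$, and then from $m_{w'}$ permutations. We have thus bounded $\sum_{w'}|G_{ww'}|(m_w/m_{w'})^{1/2}$, and a) follows from Schur's test.

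b) By a), $m_w^{-1/2}\|\sy{u_w}_\sigma\|\le C$. So it suffices to bound from below the modulus of
\[
 m_w^{-1}\jb{\sy{u_w}_\sigma,\sy{Au_w}_\sigma}=\sum\pm\jb{u_1'\otimes\dots\otimes u_n',Au_w},
\]
where the sum runs over the distinct rearrangements of $w$.

The trivial rearrangement gives the integral of $e^{i\Theta}$ against the product measure $\prod_iA_i|u_i|^2d\te_i$. The mass of this measure is at least $(1-C/\nu)^n\ge c$. With respect to the normalized measure, resampling one variable changes $\Theta$ by $O(1/\nu)$ in $L^2$. By the Efron--Stein inequality, the variance of $\Theta$ is $O(1/\nu)$. So this term has modulus at least $c/2$ for large $\nu$.

Now consider a rearrangement which differs from $w$ exactly on a set $T$ of $t\ge2$ places. Put $d'=|V\setminus T|$. Then $d^{d/2}\le2^{t+d'}t^{t/2}d'^{\,d'/2}$. Summing \eqref{contrib} over $V$, with $r=0$, bounds the term by $(C\sqrt t/\nu)^t\prod_{i\in T}\omega_i$.

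The rearrangement is induced by a permutation with support $T$, which has at most $t/2$ non-trivial cycles. We sum over a starting point for each cycle, over the lengths of the cycles, and then over their successive elements. As the multiplicities are bounded, the sum of $\prod_{i\in T}\omega_i$ over all these permutations is at most
\[
 C^t\sum_{j\le t/2}\binom nj\le\big(C\sqrt{\nu/t}\big)^t .
\]
So the non-trivial rearrangements contribute at most $\sum_{t\ge2}(C/\sqrt\nu)^t$, which tends to zero.
\end{proof}

\end{document}
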